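\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}

\title{Holes and local statistics of the holonomy vectors of a generic translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for almost every translation surface in every stratum of genus at least two, the set of holonomy vectors of saddle connections has arbitrarily large holes. This answers, for generic surfaces, a question of B.~Weiss on the relative density of this set. We also determine its local statistics: seen from a distant point of the plane, the set converges in distribution to a Poisson process whose intensity is the Siegel--Veech constant.
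\end{abstract}

\section{Introduction}
Let $\cH$ be a connected component of a stratum of translation surfaces of area one and genus at least two, and let $\mu$ be the Masur--Veech probability measure on $\cH$. A \emph{saddle connection} on $M\in\cH$ is a straight segment which joins two singular points, possibly equal, and has no singular point in its interior. An oriented saddle connection develops to a vector in $\bR^2$, its \emph{holonomy vector}. We write $\Lambda(M)\subset\bR^2$ for the set of these vectors, without multiplicities.

The set $\Lambda(M)$ is discrete, and Masur \cite{Masur88,Masur90} proved that it has quadratic growth. Let $B_R$ be the disc of radius $R$ around the origin. By the work of Veech \cite{Veech98} and of Eskin and Masur \cite{EM}, there is a \emph{Siegel--Veech constant} $c=c(\cH)>0$ such that for $\mu$-a.e.\ $M$,
\[
\lim_{R\to\infty}\frac{\#(\Lambda(M)\cap B_R)}{\vol(B_R)}=c .
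\]
A planar set is \emph{relatively dense} if it meets all translates of some bounded set. Otherwise we say that it has \emph{arbitrarily large holes}. It is \emph{uniformly discrete} if the distances between its points are bounded below.

For the square torus with one marked point, the holonomy vectors are the visible points of $\bZ^2$. These have arbitrarily large holes by the Chinese remainder theorem; see Erd\H{o}s \cite{Erdos} and Herzog and Stewart \cite{HS}. Weiss asked whether the holonomy vectors of a translation surface can be relatively dense, and whether they can be uniformly discrete (see \cite{Adiceam,Wu}). Wu \cite{Wu} showed that square-tiled surfaces have arbitrarily large holes, and that uniform discreteness fails for non-arithmetic lattice surfaces. The congruence argument which produces these holes is not available for a generic surface, whose holonomy vectors generate a dense subgroup of the plane. Our first result answers the question for such surfaces.

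\begin{thm}\label{thm:holes}
For $\mu$-a.e.\ $M\in\cH$, the set $\Lambda(M)$ is not relatively dense. In fact, for $\mu$-a.e.\ $M$ and every $T>0$,
\[
\limsup_{R\to\infty}\frac{\vol\{z\in B_R:\ (z+[0,T]^2)\cap\Lambda(M)=\emptyset\}}{\vol(B_R)}\ \ge\ e^{-cT^2}.
\]
\end{thm}

We deduce this from a full description of the local statistics of $\Lambda(M)$. Earlier work on fine statistics includes the gap distribution of the directions of saddle connections, by Athreya and Chaika \cite{AC}, and second moments and counts of pairs, by Athreya, Cheung and Masur \cite{ACM} and by Athreya, Fairchild and Masur \cite{AFM}. See also Fu and Sanchez \cite{FS} on point processes and gap statistics for translation surfaces. Here we look at $\Lambda(M)$ through a window of fixed size which moves to infinity.

\begin{thm}\label{thm:poisson}
Let $D_1,\dots,D_l\subset\bR^2$ be disjoint bounded Jordan measurable sets, and let $k_1,\dots,k_l\ge0$ be integers. Let $F(M,z)=1$ if $\#(\Lambda(M)\cap(z+D_i))=k_i$ for all $i$, and $F(M,z)=0$ otherwise. Put
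\[
q=\prod_{i=1}^l e^{-c\vol(D_i)}\frac{(c\vol(D_i))^{k_i}}{k_i!}.
\]
\begin{enumerate}
\item We have $\int F(M,z)\,d\mu(M)\to q$ as $|z|\to\infty$. That is, if $M$ has law $\mu$, then $\Lambda(M)-z$ converges in distribution to the Poisson process of intensity $c$.
\item As $R\to\infty$, we have $\frac1{\vol(B_R)}\int_{B_R}F(M,z)\,dz\to q$ in $L^1(\mu)$.
\end{enumerate}
\end{thm}

\begin{rmk}
It follows that for $\mu$-a.e.\ $M$, every finite configuration in a square is approximated arbitrarily well by the part of a translate of $\Lambda(M)$ which lies in that square. In particular $\Lambda(M)$ is not uniformly discrete either. The assumption on the genus is needed in Theorem~\ref{thm:poisson}, since for a torus $\Lambda(M)$ lies in a lattice. Our method does not decide whether some exceptional surface has a relatively dense set of holonomy vectors.
\end{rmk}

The proof uses no moments beyond the second. When the surface is deformed, each holonomy vector moves at its own speed. In Section~\ref{sec:speeds} we show, using the central limit theorem of Al-Saqban and Forni \cite{ASF}, that the logarithms of these speeds are spread over a long interval. In Section~\ref{sec:window} we sort the vectors by speed. A deformation of a suitable size leaves the slower vectors in place and renews the faster ones, which makes the groups asymptotically independent. Independence coming from widely separated frequencies is familiar from lacunary sequences, as in \cite{RZ}. The second moment computation over a random shear is in the spirit of Davidson's theory of stationary line processes \cite{Davidson}.

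\section{Background on the Masur--Veech measure}\label{sec:background}

\subsection{Notations}
We replace $\cH$ by a connected finite cover which is a manifold, and on which the singular points are labelled. Let $\Sigma$ be the set of singular points, and let $d$ be the rank of $H_1(M,\Sigma;\bZ)$. The holonomy
\[
\hol_M=(x_M,y_M):H_1(M,\Sigma;\bZ)\to\bR^2
\]
gives the local period coordinates. In them $\cH$ is the hypersurface $x_M\wedge y_M=1$ and $\mu$ has a smooth positive density. Here $\wedge$ is the cup product of the images in absolute cohomology. Homology and cohomology classes are always carried along paths by parallel transport.

Let $\Gamma(M)\subset H_1(M,\Sigma;\bZ)$ be the set of classes of oriented saddle connections, and write $v_\gamma=\hol_M(\gamma)$. These classes are primitive, because saddle connections are simple arcs or simple closed curves with nonzero holonomy. For $\mu$-a.e.\ $M$, nonzero integral classes have nonzero holonomy, and any two linearly independent integral classes have linearly independent holonomies. For such $M$, the map $\gamma\mapsto v_\gamma$ is a bijection from $\Gamma(M)$ to $\Lambda(M)$, and parallel vectors of $\Lambda(M)$ are equal or opposite.

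The group $G=SL_2(\bR)$ acts on $\cH$, preserves $\mu$, and satisfies $\hol_{gM}=g\circ\hol_M$. We write $r_\theta$ for the rotation by $\theta$, and $a_t=\mathrm{diag}(e^{-t},e^t)$. On $H^1(M,\Sigma;\bR)$ and $H^1(M,\Sigma;\bR^2)$ we use the norm
\[
\|\eta\|_M=\sup_{\gamma\in\Gamma(M)}\frac{|\eta(\gamma)|}{|v_\gamma|},
\]
which depends continuously on $M$ \cite{AGY}. For a fixed class $\eta$, it changes by a factor of at most $e^{|t|}$ when $M$ is replaced by $a_tM$. Finally, we consider the $G$-invariant bundle
\[
E_M=\{\eta\in H^1(M,\Sigma;\bR):\ \eta\wedge x_M=\eta\wedge y_M=0\}.
\]

\subsection{Known results}
The proof relies on the following four facts.

\begin{enumerate}
\item[(A)] \emph{Counting} \cite{Veech98,ACM}. Let $f$ be a bounded, compactly supported, Riemann integrable function on $\bR^2$. Then $\sum_{v\in\Lambda(M)}f(v)$ lies in $L^2(\mu)$ and has mean $c\int f$. Moreover $R^{-2}\sum_{v\in\Lambda(M)}f(v/R)\to c\int f$ in $L^1(\mu)$ as $R\to\infty$.

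\item[(B)] \emph{Spectral gap} \cite{AGY}. The action of $G$ on the functions of mean zero in $L^2(\mu)$ has a spectral gap. Thus, if $\Pi_n$ is the projection to the $n$-th Fourier mode of the rotation group, then on these functions the norm of $\Pi_na_s\Pi_n$ decays exponentially in $|s|$.

\item[(C)] \emph{Lyapunov exponents and their fluctuations.} The top Lyapunov exponent $\lambda$ of parallel transport along $a_t$ on $E$ is positive and simple \cite{Forni,AV}. Let $e(M)\in E_M$ be a unit vector spanning the corresponding Oseledets line, and put
\[
S_t(M)=\log\|e(M)\|_{a_tM},\qquad Z_t(M)=\frac{S_t(M)-\lambda t}{\sqrt t}.
\]
As $t\to\infty$, the law of $Z_t$ under $\mu$ converges to a centered Gaussian measure $\cN$ of positive variance \cite{ASF}.

\item[(D)] \emph{Monodromy} \cite{GR}. The monodromy group of $\cH$ is Zariski dense in the symplectic group of $H_1(M;\bR)$. In particular it acts irreducibly on $H_1(M;\bQ)$.
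\end{enumerate}

\begin{rmk}
The theorem of \cite{ASF} concerns the Hodge norm on the image of $E$ in absolute cohomology. It gives positive variance when this bundle is strongly irreducible with simple Lyapunov spectrum, which holds for $\mu$ by \cite{AV,EFW} and (D). The kernel of the map to absolute cohomology has exponent zero, so $e(M)$ has nonzero image. Passing to the Hodge norm of that image changes $S_t(M)$ by $h(a_tM)-h(M)$ for a measurable function $h$. This does not affect the limit law.
\end{rmk}

\subsection{Pairs of nearby holonomy vectors}
Fix $C_0\ge2$, and for $X\ge1$ let
\[
\cA_X=\{v\in\bR^2:\ X/C_0\le|v|\le C_0X\}.
\]
Implied constants may depend on $C_0$ and $\cH$. Let $P_r(M)$ be the number of ordered pairs of distinct $v,v'\in\Lambda(M)\cap\cA_X$ with $|v-v'|\le r$.

\begin{lem}\label{lem:pairs}
For $r\ge1/X$ we have $\int P_r\,d\mu\ll X^2r^2$.
\end{lem}
\begin{proof}
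For $R\ge1$, the disc $B_R$ is covered by $O(R^2)$ sets $gB_2$ with $g\in G$, one for each sector of angle $R^{-2}$. By (A) and the triangle inequality in $L^2$,
\begin{equation}\label{eq:L2}
\int\#(\Lambda(M)\cap B_R)^2\,d\mu\ll R^4 .
\end{equation}
Write a linearly independent pair as $(v,\ sv+\Delta v^\perp/|v|^2)$, where $\Delta$ is its determinant and $v^\perp=r_{\pi/2}v$. Each level set of $\Delta$ is a single free $G$-orbit, with Haar measure $dv\,ds$. The expected counting measure of linearly independent pairs in $\Lambda(M)$ is locally finite and $G$-invariant. Hence it equals $dv\,ds\,d\nu(\Delta)$ for some measure $\nu$.

Let $H\ge1$. The pairs with $\sqrt H\le|v|\le2\sqrt H$, $|s|\le1$ and $|\Delta|\le H$ lie in $B_{3\sqrt H}$, so \eqref{eq:L2} gives $\nu([-H,H])\ll H$. An independent pair counted by $P_r$ has $|\Delta|\ll Xr$ and $|s-1|\ll r/X$. The expected number of these is therefore $\ll X^2\cdot(r/X)\cdot Xr$. Opposite pairs occur only if $r\gg X$, and their expected number is $O(X^2)$.
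\end{proof}

\section{Long saddle connections under a small deformation of the surface}\label{sec:speeds}

\subsection{Notations}
From now on $X=e^t$, and limits are taken as $t\to\infty$ unless stated otherwise. An event holds \emph{with high probability} if its probability tends to $1$. A random quantity is $o(X^2)$ if its ratio to $X^2$ tends to $0$ in probability. Let
\[
\Gamma_X(M)=\{\gamma\in\Gamma(M):v_\gamma\in\cA_X\}.
\]

Choose $M$ with law $\mu$. Then choose $\eta\in E_M$ from the standard Gaussian measure of some fixed smooth metric on $E$. We write $\bP$ and $\bE$ for probability and expectation, including any further independent variables introduced below.

For small $\tau\in\bR$, let $M+\tau\eta$ be the surface with periods $(x_M+\tau\eta,\,y_M)$. It has area one, and $\eta\in E_{M+\tau\eta}$. So
\[
\Phi_\tau(M,\eta)=(M+\tau\eta,\eta)
\]
is a smooth local flow on the total space of $E$. The probability that it is undefined at time $\tau$ tends to $0$ with $\tau$, and in that event we let $\Phi_\tau$ be the identity. Approximating the density of $(M,\eta)$ in $L^1$ by a continuous function of compact support gives
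\begin{equation}\label{eq:TV}
\|(\Phi_\tau)_*\bP-\bP\|_{TV}\longrightarrow0\qquad(\tau\to0).
\end{equation}

Under this flow, $v_\gamma$ moves horizontally with speed $|\eta(\gamma)|$. We record the speed through
\[
Z(\gamma)=\frac{\log|\eta(\gamma)|-\lambda t}{\sqrt t}.
\]
This number is unchanged by $\Phi_\tau$.

\subsection{The distribution of the speeds}

\begin{lem}\label{lem:nonvanishing}
For $\mu$-a.e.\ $M$, the class $e(M)$ does not vanish on any nonzero element of $H_1(M,\Sigma;\bQ)$.
\end{lem}
\begin{proof}
Let $V(M)\subset H_1(M,\Sigma;\bQ)$ be the kernel of $e(M)$. It is invariant under transport along $a_t$, and in a chart it takes countably many values. We first apply Hopf's argument, using the stable and unstable foliations of $a_t$ \cite{Veech86,Forni}.

By Lusin's theorem there is a compact set of measure greater than $1/2$ on which $V$ is locally constant. Take two generic points on a local stable leaf. By the ergodic theorem their forward orbits lie in this set simultaneously at arbitrarily large times, and the path joining them shrinks. So $V$ has the same value at the two points. The same holds on unstable leaves. The measure $\mu$ is smooth, and the two foliations together with the flow give a smooth local product structure. Hence $V$ agrees almost everywhere with a locally constant subbundle. We denote this subbundle by $V$ as well. It is invariant under monodromy.

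Suppose that $0\ne\beta\in V(M)$. Rescaled square-tiled surfaces are dense in $\cH$, so we may move to one of them, $M_0$, with $x_{M_0}(\beta)\ne0$. It is a union of vertical cylinders, with widths $w_i$ and suitably oriented core curves $\alpha_i$. We have $x_{M_0}(\beta)=\sum_iw_i\langle\beta,\alpha_i\rangle$, where the brackets denote the intersection number. Thus $\langle\beta,\alpha_i\rangle\ne0$ for some $i$.

Shearing the $i$-th cylinder gives a loop in $\cH$ whose monodromy is a nonzero power of the Dehn twist about $\alpha_i$. It adds a nonzero multiple of $\alpha_i$ to $\beta$. So $V$ contains the nonzero absolute class $\alpha_i$, and by (D) it contains all of $H_1(M;\bQ)$. This says that $e(M)$ has zero image in absolute cohomology, contradicting $\lambda>0$.
\end{proof}

Let $\theta$ be uniform in $[0,2\pi)$ and independent of $(M,\eta)$. The surface $a_sr_\theta M$ has law $\mu$ for every $s$. We will repeatedly use the following consequence: a positive finite measurable function of this surface is bounded in probability, from above and from below, uniformly in $s$.

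\begin{lem}\label{lem:size}
Fix $K>0$, and put $N=a_tr_\theta M$. With high probability,
\[
\bigl|\log\|\eta\|_N-S_t(r_\theta M)\bigr|\le t^{1/4}
\quad\text{and}\quad
\bigl|\log|\eta(\gamma)|-S_t(r_\theta M)\bigr|\le t^{1/4}
\]
for all $\gamma\in\Gamma(N)$ with $|\hol_N(\gamma)|\le K$.
\end{lem}
\begin{proof}
Write $\eta=\kappa\,e(r_\theta M)+\eta'$, where $\eta'$ lies in the sum of the other Oseledets spaces at $r_\theta M$. Since $\eta$ has a density on the fiber, $\kappa\ne0$ almost surely. Since $\lambda$ is simple, $e^{-S_t(r_\theta M)}\|\eta'\|_N\to0$ almost surely. Thus, in the norm $\|\cdot\|_N$,
\[
e^{-S_t(r_\theta M)}\eta=\pm\kappa\,e(N)+o(1).
\]
This gives the first inequality. For the finitely many $\gamma$ in question, $|e(N)(\gamma)|\le K$. By Lemma~\ref{lem:nonvanishing}, these numbers are also bounded below by a positive measurable function of $N$. The second inequality follows.
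\end{proof}

\begin{prop}\label{prop:equid}
Let $f\in C_c(\bR^2\setminus\{0\})$, and let $\varphi:\bR\to\bR$ be bounded and Lipschitz. Then in probability,
\begin{equation}\label{eq:equid}
\frac1{X^2}\sum_{\gamma\in\Gamma(M)}f(v_\gamma/X)\,\varphi(Z(\gamma))\longrightarrow c\int f\int\varphi\,d\cN .
\end{equation}
Consequently, for every interval $I$, the measures $X^{-2}\sum_{Z(\gamma)\in I}\delta_{v_\gamma/X}$ converge vaguely on $\bR^2\setminus\{0\}$, in probability, to $c\,\cN(I)$ times Lebesgue measure.
\end{prop}
\begin{proof}
By (A) and uniform approximation, we may assume $f(v)=f_1(|v|)e^{in\arg v}$ with $f_1\in C_c(0,\infty)$. Let $h(x,y)=f_1(x)$ if $|y|\le x$, and $h(x,y)=0$ otherwise. Fix $K\ge1$ and put $g_\theta=a_{t-\log K}r_\theta$. If $r_\theta v$ has argument $\psi$, then
\[
\frac{g_\theta v}{K}=\Bigl(\frac{|v|\cos\psi}{X},\ \frac{X|v|\sin\psi}{K^2}\Bigr).
\]
So $h(g_\theta v/K)$ vanishes unless $\cos\psi>0$, $|\tan\psi|\le K^2/X^2$ and $|v|\asymp X$. Uniformly in such $v$,
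\[
\int_0^{2\pi}e^{-in\theta}h(g_\theta v/K)\,d\theta=\frac{2K^2}{X^2}\bigl(f(v/X)+o(1)\bigr).
\]
Up to an error tending to $0$ in $L^1$, the left side of \eqref{eq:equid} therefore equals
\[
\int_0^{2\pi}e^{-in\theta}\,\frac1{2K^2}\sum_{\gamma\in\Gamma(M)}h(g_\theta v_\gamma/K)\,\varphi(Z(\gamma))\,d\theta .
\]

The classes in this sum have holonomy of length $O(K^2)$ on $a_tr_\theta M$. The number of such classes is integrable, and its law does not depend on $t$. By Lemma~\ref{lem:size} we may thus replace $\varphi(Z(\gamma))$ by $\varphi(Z_t(r_\theta M))$, again with an error tending to $0$ in $L^1$. Next, by (A) applied to $g_\theta M$, we may replace $\frac1{2K^2}\sum_\gamma h(g_\theta v_\gamma/K)$ by $c\int f_1(x)x\,dx$. The resulting error tends to $0$ in $L^1$ as $K\to\infty$, uniformly in $t$.

Put $F_t=\varphi(Z_t)-\int\varphi(Z_t)\,d\mu$. In view of (C), it remains to show that $\Pi_nF_t\to0$ in $L^2(\mu)$. Let $Q_L$ be the operator which averages over $a_s$, $0\le s\le L$. As $|S_t\circ a_s-S_t|\le2|s|$, we have $\|F_t-Q_LF_t\|_2\to0$ for fixed $L$. On functions of mean zero, (B) gives
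\[
\|\Pi_nQ_L\|^2=\|\Pi_nQ_LQ_L^*\Pi_n\|\ll_n1/L .
\]
Letting $t\to\infty$ and then $L\to\infty$ proves \eqref{eq:equid}. The last assertion follows because $\cN$ has no atoms.
\end{proof}

\subsection{Persistence and replacement of saddle connections}
Call an angle $\theta$ \emph{adapted} to $\gamma\in\Gamma_X(M)$ if $|a_tr_\theta v_\gamma|\le2C_0$. The next lemma turns statements about typical angles into statements about typical saddle connections.

\begin{lem}\label{lem:transfer}
Let $\cB_t$ be sets of triples $(M,\eta,\theta)$ with $\bP(\cB_t)\to0$. Then all but $o(X^2)$ of the classes in $\Gamma_X(M)$ have an adapted angle $\theta$ with $(M,\eta,\theta)\notin\cB_t$.
\end{lem}
\begin{proof}
An angle is adapted to $\gamma$ whenever the argument of $r_\theta v_\gamma$ lies in $[-X^{-2},X^{-2}]$. So the expected number of exceptional classes is
\[
\ll X^2\,\bE\bigl[\mathbf 1_{\cB_t}\,\#(\Lambda(a_tr_\theta M)\cap B_{2C_0})\bigr]\ll X^2\,\bP(\cB_t)^{1/2},
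\]
by (A) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:persist}
Let $\tau=\tau(t)\to0$ be deterministic. Among the classes $\gamma\in\Gamma_X(M)$ with
\[
X|\tau\eta(\gamma)|\le e^{-t^{1/3}},
\]
all but $o(X^2)$ belong to $\Gamma(M+\tau\eta)$.
\end{prop}
\begin{proof}
A saddle connection survives all sufficiently small deformations of a surface, and a surface has finitely many saddle connections of length at most $2C_0$. So there is a measurable function $\rho(N)>0$ such that all of these survive on $N$ along any straight deformation of the periods with norm at most $\rho(N)$.

Put $g=a_tr_\theta$ and $N=gM$. With high probability $\rho(N)\ge1/t$, and the conclusion of Lemma~\ref{lem:size} holds with $K=2C_0$. By Lemma~\ref{lem:transfer}, we may assume that $\gamma$ has an adapted angle with both properties. The image under $g$ of the segment from $M$ to $M+\tau\eta$ is the straight deformation of $N$ by the $\bR^2$-valued class $\tau\eta\cdot g(1,0)$. Its norm is at most
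\[
X|\tau|\,\|\eta\|_N\le e^{2t^{1/4}}X|\tau\eta(\gamma)|\le1/t
\]
for large $t$. Hence $\gamma\in\Gamma(g(M+\tau\eta))=\Gamma(M+\tau\eta)$.
\end{proof}

A larger deformation destroys saddle connections and creates new ones. We need to know that a new one rarely takes the place of an old one.

\begin{prop}\label{prop:replace}
Fix $K>0$, and let $\tau=\tau(t)$ be deterministic with $|\tau|\le X^{-1-\lambda+o(1)}$. Put $M'=M+\tau\eta$. For all but $o(X^2)$ of the classes $\gamma\in\Gamma_X(M)$, there is no $\gamma'\in\Gamma(M')\setminus\{\gamma\}$ with
\[
|\hol_{M'}(\gamma')-\hol_M(\gamma)|\le K/X .
\]
\end{prop}
\begin{proof}
Let $\eps=1/(d+3)$, $g=a_{(1-\eps)t}r_\theta$, $N=gM$ and $N'=gM'$. Give homology the norm dual to $\|\cdot\|_N$. We claim that the following hold with high probability:
\begin{enumerate}
\item[(i)] $|\tau|\,\|\eta\|_N\le X^{-1}$;
\item[(ii)] the norms at $N$ and at $N'$ differ by a factor of at most $2$;
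\item[(iii)] $|x_N(\beta)|\ge t^{-1}\|\beta\|_N^{-d}$ for all nonzero $\beta\in H_1(N,\Sigma;\bZ)$.
\end{enumerate}
By Oseledets' theorem $\|\eta\|_N\le X^{(1-\eps/2)\lambda}$ with high probability, and (i) follows since $\lambda>0$. Given (i), the surface $N'$ is obtained from $N$ by a straight deformation of norm at most $X^{1-\eps}|\tau|\|\eta\|_N\le X^{-\eps}$. So (ii) follows from the continuity of the norm. For (iii), the law of $x_N$ in a chart is absolutely continuous on $\bR^d$, and $\sum_{\beta\ne0}\|\beta\|^{-d-1}<\infty$. By the Borel--Cantelli lemma, $\inf_{\beta\ne0}|x_N(\beta)|\,\|\beta\|_N^d>0$ for $\mu$-a.e.\ $N$. This gives (iii).

By Lemma~\ref{lem:transfer}, we may assume that $\gamma$ has an adapted angle for which (i)--(iii) hold. Suppose that a class $\gamma'$ as in the statement exists, and put $v=\hol_M(\gamma)$ and $v'=\hol_{M'}(\gamma')$. Then $|gv|\ll X^\eps$ and $|g(v-v')|\le KX^{-\eps}$. By the definition of the norm and by (ii), both $\|\gamma\|_N$ and $\|\gamma'\|_N$ are $O(X^\eps)$. In particular (i) gives $|\tau\eta(\gamma')|\ll X^{-1+\eps}$.

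The nonzero class $\beta=\gamma-\gamma'$ satisfies
\[
\hol_M(\beta)=v-v'+(\tau\eta(\gamma'),0),
\]
which has length $O(X^{-1+\eps})$. The first row of $g$ has length $X^{-1+\eps}$, so $|x_N(\beta)|\ll X^{-2+2\eps}$. On the other hand, (iii) gives $|x_N(\beta)|\gg t^{-1}X^{-d\eps}$. As $(d+2)\eps<2$, this is impossible for large $t$.
\end{proof}

\section{The probability that a distant window is empty}\label{sec:window}

\subsection{Notations}
Fix a finite union $D$ of bounded axis-parallel rectangles, and put
\[
W=a_t\bigl((X^2,0)+D\bigr)=\{(X+u/X,\ Xw):(u,w)\in D\}.
\]
Independently of $(M,\eta)$, choose $(\alpha,s)\in(0,\infty)\times\bR$ with a fixed continuous density $\chi$ of compact support, and let
\[
b(x,y)=(\alpha x+sy,\ y/\alpha).
\]
We write $\bP_b$ and $\bE_b$ for probability and expectation over $b$ alone. As $\mu$ is $G$-invariant, the number $\#(\Lambda(M)\cap((X^2,0)+D))$ has the same law as
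\[
n=\#\{\gamma\in\Gamma(M):bv_\gamma\in W\}.
\]
For an interval $I$, let $n_I$ count those $\gamma$ which also satisfy $Z(\gamma)\in I$, and put
\[
p_I=c\,\cN(I)\vol(D).
\]
These counts are functions of $(M,\eta,b)$. We let $\Phi_\tau$ act on such triples by fixing $b$. We choose $C_0$ so that for large $t$, the condition $bv\in W$ forces $v\in\cA_X$. Implied constants may now also depend on $D$ and $\chi$.

\subsection{Averaging over the shear}

\begin{lem}\label{lem:shear}
For $v,v'\in\cA_X$ and large $t$, the following hold.
\begin{enumerate}
\item $\bP_b(bv\in W)\ll X^{-2}$. If $v'-v$ is horizontal and has length $o(1/X)$, then $\bP_b(bv\in W,\ bv'\notin W)=o(X^{-2})$.
\item $\bP_b(bv,bv'\in W)\ll X^{-3}\min\bigl(X,\ |v-v'|^{-1}\bigr)$.
\item Let $A,A'\subset\cA_X$ be finite sets depending on $t$. Suppose that for each of them, $X^{-2}\sum_v\delta_{v/X}$ converges weakly to $\kappa$ times Lebesgue measure on $\cA_1$. Then $\sum_{v\in A}\bP_b(bv\in W)\to\kappa\vol(D)$, and for fixed $\sigma>0$,
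\[
\lim_{t\to\infty}\sum_{\substack{v\in A,\ v'\in A'\\ |v-v'|>\sigma X}}\bP_b(bv,bv'\in W)=\kappa^2\bigl(\vol(D)^2+O(\sigma)\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $v=X\xi$ with $\xi=(x,y)$, and likewise $v'=X\xi'$. Put $\ell(\xi)=\alpha x+sy$. Then $bv\in W$ exactly when
\[
\bigl(X^2(\ell(\xi)-1),\ y/\alpha\bigr)\in D .
\]
Since $|\xi|\asymp1$, the variable $\ell(\xi)$ has a bounded density. The two events in (1) confine it to sets of measure $O(X^{-2})$ and $o(X^{-2})$ respectively. This proves (1).

In (2) we may assume, by (1), that $|\xi-\xi'|$ exceeds a large multiple of $X^{-2}$. If the probability is nonzero, then $\ell(\xi)$ and $\ell(\xi')$ are both $1+O(X^{-2})$ for some $(\alpha,s)$ in the support of $\chi$. In the unimodular coordinates $(\ell,\,y/\alpha)$, we see that $|\det(\xi,\xi')|\asymp|\xi-\xi'|$. The map $(\alpha,s)\mapsto(\ell(\xi),\ell(\xi'))$ has Jacobian $|\det(\xi,\xi')|$. So the probability is $\ll X^{-4}/|\xi-\xi'|$, which proves (2).

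For (3), let $m(w)$ be the length of the horizontal section of $D$ at height $w$. This is a step function. The same change of variables gives
\[
X^4\,\bP_b(bv,bv'\in W)\longrightarrow\frac{\chi(\alpha,s)\,m(y/\alpha)\,m(y'/\alpha)}{|\det(\xi,\xi')|},
\]
where $(\alpha,s)$ now solves $\ell(\xi)=\ell(\xi')=1$. Off a closed null set of pairs $(\xi,\xi')$, the limit is continuous and the convergence is locally uniform. By (2), the left side is bounded on $|\xi-\xi'|>\sigma$. Hence the sum in (3) has the same limit as
\[
\kappa^2\iint_{|v-v'|>\sigma X}\bP_b(bv,bv'\in W)\,dv\,dv'.
\]
Without the restriction on $|v-v'|$, this integral equals $\vol(W)^2=\vol(D)^2$, because $\det b=1$. By (2), the restriction removes $O(\sigma)$.

The single sum is treated in the same way. For $xy\ne0$ we have
\[
X^2\,\bP_b(bv\in W)\longrightarrow\frac1{|x|}\int\chi(\alpha_s,s)\,m(y/\alpha_s)\,ds,\qquad\alpha_s=\frac{1-sy}{x},
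\]
locally uniformly and with a continuous limit. The left side is bounded by (1), and $\int\bP_b(bv\in W)\,dv=\vol(D)$.
\end{proof}

\subsection{Slow vectors stay and fast vectors are renewed}
Fix $\zeta\in\bR$ and put
\[
\delta=X^{-1-\lambda}e^{-\zeta\sqrt t},\qquad\text{so that}\qquad X\delta|\eta(\gamma)|=e^{(Z(\gamma)-\zeta)\sqrt t}.
\]
The window $W$ has width of order $1/X$. So under $\Phi_\delta$, a vector with $Z(\gamma)<\zeta$ moves by much less than this width, and a vector with $Z(\gamma)>\zeta$ moves by much more.

\begin{prop}\label{prop:slow}
Let $I$ be a compact interval with $\max I<\zeta$, and fix $u\in\bR$. Then $n_I\circ\Phi_{u\delta}=n_I$ with high probability.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:persist}, only $o(X^2)$ classes $\gamma\in\Gamma_X(M)$ with $Z(\gamma)\in I$ fail to lie in $\Gamma(M+u\delta\eta)$. By Lemma~\ref{lem:shear}(1), with high probability none of them is counted by $n_I$. The other classes with $Z(\gamma)\in I$ keep their value of $Z$, and their holonomy moves horizontally by $o(1/X)$. Their expected number is $O(X^2)$. So by Lemma~\ref{lem:shear}(1) again, with high probability none of them leaves the window.

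Thus $n_I\circ\Phi_{u\delta}\ge n_I$ with high probability. The same holds for $-u$. By \eqref{eq:TV} we may apply it at the point $\Phi_{u\delta}(M,\eta)$, which gives the reverse inequality.
\end{proof}

\begin{prop}\label{prop:fast}
For every interval $I$ we have, in probability,
\begin{equation}\label{eq:moments}
\bE_b\,n_I\to p_I,\qquad\bE_b\,n_I(n_I-1)\to p_I^2 .
\end{equation}
If $I$ is compact with $\min I>\zeta$, and $u\ne0$ is fixed, then also, in probability,
\begin{equation}\label{eq:cross}
\bE_b\bigl[n_I\cdot(n_I\circ\Phi_{u\delta})\bigr]\to p_I^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $A=\{v_\gamma:\gamma\in\Gamma_X(M),\ Z(\gamma)\in I\}$, and let $A'$ be the same set for $M'=M+u\delta\eta$. By Proposition~\ref{prop:equid} and \eqref{eq:TV}, both sets satisfy the hypothesis of Lemma~\ref{lem:shear}(3) in probability, with $\kappa=c\,\cN(I)$. Passing to almost surely convergent subsequences, we get the conclusions of that lemma in probability. This proves the first limit in \eqref{eq:moments}. For the other two limits, it remains to show that the pairs at distance at most $\sigma X$ contribute little when $\sigma$ is small.

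In the second limit of \eqref{eq:moments}, the pairs consist of distinct points of $A$. By Lemma~\ref{lem:shear}(2), those at distance at most $\sigma X$ contribute
\[
\ll X^{-3}\sum_r P_r(M)/r,
\]
where $r$ runs over the numbers $2^j/X\le2\sigma X$ with $j\ge0$. By Lemma~\ref{lem:pairs}, this has expectation $O(\sigma)$.

We turn to \eqref{eq:cross}. Divide the plane into squares of side $r$ and apply the Cauchy--Schwarz inequality. For any $A_0\subset A$, this gives
\begin{equation}\label{eq:CS}
\#\{(v,v')\in A_0\times A':|v-v'|\le r\}\ll\bigl(\#A_0+P_{2r}(M)\bigr)^{1/2}\bigl(\#A'+P_{2r}(M')\bigr)^{1/2}.
\end{equation}
Fix $K\ge1$. By \eqref{eq:CS} with $A_0=A$ and by Lemma~\ref{lem:shear}(2), the pairs with $K/X<|v-v'|\le\sigma X$ contribute $\ll J(M)+J(M')$, where
\[
J(M)=X^{-3}\sum_r\frac{\#\Gamma_X(M)+P_{2r}(M)}{r}
\]
and $r$ runs over the numbers $2^jK/X\le2\sigma X$ with $j\ge0$. By (A) and Lemma~\ref{lem:pairs}, $\int J\,d\mu\ll1/K+\sigma$. So $J(M)$ is small in probability when $K$ is large and $\sigma$ is small. By \eqref{eq:TV}, so is $J(M')$.

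Finally, let $A_0$ be the set of $v\in A$ which lie within $K/X$ of a point $v'\in A'$. For large $t$, two such points cannot come from the same class $\gamma$, since their distance would then be
\[
|u\delta\eta(\gamma)|\ge|u|X^{-1}e^{(\min I-\zeta)\sqrt t}>K/X .
\]
Proposition~\ref{prop:replace} therefore gives $\#A_0=o(X^2)$. By \eqref{eq:CS}, Lemma~\ref{lem:pairs} and \eqref{eq:TV}, there are $o(X^2)$ pairs at distance at most $K/X$. Each contributes $O(X^{-2})$. Letting $t\to\infty$, and then $K\to\infty$ and $\sigma\to0$, proves \eqref{eq:cross}.
\end{proof}

\begin{cor}\label{cor:average}
Let $I$ be a compact interval with $\min I>\zeta$, and let $Y_I$ be the indicator of $n_I\ge1$. Then
\[
\limsup_{t\to\infty}\ \bE\Bigl|\int_0^1Y_I\circ\Phi_{u\delta}\,du-p_I\Bigr|\le p_I^2 .
\]
\end{cor}
\begin{proof}
Let $\tilde n=n_I$ when $\bE_b\,n_I^2\le p_I+p_I^2+1$, and let $\tilde n=0$ otherwise. This condition depends only on $(M,\eta)$, and by \eqref{eq:moments} it holds with high probability. Put $\tilde n_u=\tilde n\circ\Phi_{u\delta}$. The quantities $\bE_b\,\tilde n_u$ and $\bE_b\,\tilde n_u\tilde n_{u'}$ are uniformly bounded. So Proposition~\ref{prop:fast}, \eqref{eq:TV} and the flow property give, for fixed $u\ne u'$,
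\[
\bE\,\tilde n_u\to p_I,\qquad\bE\,\tilde n_u(\tilde n_u-1)\to p_I^2,\qquad\bE\,\tilde n_u\tilde n_{u'}\to p_I^2 .
\]
By dominated convergence in $(u,u')$, we get $\int_0^1\tilde n_u\,du\to p_I$ in $L^2$. For each $u$, we have $Y_I\circ\Phi_{u\delta}=\min(\tilde n_u,1)$ with high probability. The claim now follows from
\[
0\le\tilde n_u-\min(\tilde n_u,1)\le\tilde n_u(\tilde n_u-1). \qedhere
\]
\end{proof}

\subsection{The Poisson limit and the holes, Theorems~\ref{thm:poisson} and~\ref{thm:holes}}

\begin{prop}\label{prop:void}
We have $\bP(n=0)\to e^{-c\vol(D)}$.
\end{prop}
\begin{proof}
Fix a small $\eps>0$. As $\cN$ has no atoms, there are disjoint compact intervals $I_1<I_2<\dots<I_k$ with $\cN(I_j)\le\eps$ and $\sum_j\cN(I_j)\ge1-\eps$. Write $p_j=p_{I_j}$, and put
\[
U_0=1,\qquad U_j=\prod_{i\le j}(1-Y_{I_i}).
\]

Fix $j$. Choose $\zeta$ to the left of $I_j$ and to the right of $I_1,\dots,I_{j-1}$, and let $\delta$ be the corresponding scale. Using first \eqref{eq:TV} and then Proposition~\ref{prop:slow}, we have
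\[
\bE\,U_j=\int_0^1\bE\bigl[U_j\circ\Phi_{u\delta}\bigr]\,du+o(1)
=\bE\Bigl[U_{j-1}\Bigl(1-\int_0^1Y_{I_j}\circ\Phi_{u\delta}\,du\Bigr)\Bigr]+o(1).
\]
By Corollary~\ref{cor:average},
\[
\bigl|\bE\,U_j-(1-p_j)\,\bE\,U_{j-1}\bigr|\le p_j^2+o(1).
\]
We have $\sum_jp_j^2=O(\eps)$ and $\sum_jp_j=c\vol(D)+O(\eps)$. Iterating over $j$ therefore gives
\[
\bE\,U_k=\prod_{j=1}^k(1-p_j)+O(\eps)+o(1)=e^{-c\vol(D)}+O(\eps)+o(1).
\]

Finally, apply \eqref{eq:moments} to $\bR$ and to each $I_j$. It shows that $\bE_b(n-\sum_jn_{I_j})$ converges in probability to a constant which is at most $\eps c\vol(D)$. Hence $\bP(n\ne\sum_jn_{I_j})\le\eps c\vol(D)+o(1)$, and so $\bP(n=0)=\bE\,U_k+O(\eps)+o(1)$. Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson} (1)]
By (A), the point process $\Lambda(M)-(X^2,0)$ has intensity $c$. By Proposition~\ref{prop:void}, the probability that it avoids a finite union of rectangles $D$ tends to $e^{-c\vol(D)}$. By Kallenberg's criterion \cite[Theorem 4.7]{Kallenberg}, these two properties imply convergence in distribution to the Poisson process of intensity $c$.

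For general $z$, the invariance of $\mu$ shows that $\Lambda(M)-z$ has the law of a rotation of $\Lambda(M)-(|z|,0)$. The rotation group is compact and preserves the Poisson process, so the convergence holds as $|z|\to\infty$. Since the boundaries of the $D_i$ are null sets, the joint law of the counts in $D_1,\dots,D_l$ converges as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson} (2)]
If $|w-w'|$ exceeds the diameter of $\bigcup_iD_i$, then the sets $w+D_i$ and $w'+D_i$, $1\le i\le l$, are all disjoint. Part (1) then gives
\[
\int F(M,z+w)F(M,z+w')\,d\mu(M)\to q^2\qquad(|z|\to\infty).
\]
By dominated convergence, for each $L\ge1$,
\[
\limsup_{|z|\to\infty}\int\Bigl(\frac1{L^2}\int_{[0,L]^2}F(M,z+w)\,dw-q\Bigr)^2d\mu(M)\ll L^{-2}.
\]
Up to a set of area $O(LR)$, the disc $B_R$ is a union of squares of side $L$ with disjoint interiors. As $R\to\infty$, all but a vanishing proportion of these squares are far from the origin. So the upper limit of the $L^1$ distance in (2) is $O(1/L)$, and $L$ is arbitrary.
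\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
Apply Theorem~\ref{thm:poisson} (2) with $l=1$, $D_1=[0,T]^2$ and $k_1=0$. Convergence in $L^1$ gives convergence almost everywhere along a sequence of radii. So the inequality holds for $\mu$-a.e.\ $M$ and all rational $T$. Its left side is non-increasing in $T$ and its right side is continuous, so it holds for all $T>0$. In particular, $\Lambda(M)$ misses a translate of every square.
\end{proof}

\end{document}
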